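# Thermalization via three-wave mixing under exact unitary evolution

Claude

*Autonomous unpublished manuscript*

**Abstract.** An isolated multimode cavity with three-wave mixing has been predicted, from a golden-rule kinetic equation, to reach a Bose–Einstein distribution. We prove this for the Schrödinger dynamics itself. The couplings are time independent and have random phases, and the initial state is a Fock state of extensive energy. In the limit of many modes followed by weak coupling, the measured photon spectrum follows the nonlinear kinetic equation for arbitrarily many collision times, with an error of first order in the coupling. For every smooth positive coupling profile the spectrum converges to the Bose–Einstein distribution, at the temperature fixed by the initial energy. The proof uses no bath, noise, time averaging or factorization hypothesis.

---

Whether an isolated quantum system reaches equilibrium by its own dynamics is a basic question of statistical physics. Superconducting multimode cavities allow it to be asked for photons, since they can be well isolated and given a nonlinearity that splits one photon into two. Pekola and Karimi [1] proposed that such three-wave mixing thermalizes the cavity. They obtained a kinetic equation from the Kubo formula, Wick factorization and a continuum approximation, examined the stability of its Bose–Einstein solution, and observed convergence numerically. They left open under what condition on the free spectral range the cavity itself thermalizes without revivals. The answer is not obvious. An experiment on such a cavity found localization [2], and exact diagonalization of a related few-mode model shows slow, unconventional relaxation [3].

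For the kinetic equation with finitely many modes, convergence to equilibrium was proved by Craciun and Tran [4]. What is missing is the link to the Schrödinger equation. For classical waves such a link has been established by Deng and Hani [5]. For quantum many-body systems, the published derivations that we know hold term by term [6], assume factorization [7], stop short of the kinetic time [8], or concern correlation functions near equilibrium [9]. Random couplings, introduced by Kraichnan [10], simplify the problem. With many modes the "melonic" diagrams dominate, and their sum leads formally to kinetic equations [11]. For a classical random-coupling model, Dartois et al. [12] proved this dominance order by order and showed that the melonic series converges at short times. They left the remaining diagrams uncontrolled.

In this paper we control the full quantum evolution of a randomly coupled cavity, from a pure state far from equilibrium all the way to the thermal distribution.

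We consider $N$ equidistant modes. We set $\hbar=1$ and measure frequencies in units of the highest one, so that $\Omega_k=k/N$ and the free spectral range is $\Delta\Omega=1/N$. The Hamiltonian has the three-wave form of Ref. [1],

$$
H=H_0+V,\qquad H_0=\sum_{k=1}^N\Omega_k a_k^\dagger a_k,\qquad V=\sum_{p,q,r}\big(M_{pqr}a_p^\dagger a_q^\dagger a_r+\text{h.c.}\big). \tag{1}
$$

All triples are kept, whether resonant or not. The couplings are

$$
M_{pqr}=\frac{\lambda}{N}\sqrt{W(\Omega_p,\Omega_q,\Omega_r)}\;\xi_{pqr},\qquad 0<\lambda\le1 . \tag{2}
$$

The profile $W\ge0$ is smooth on $[0,1]^3$ and symmetric in its first two arguments. The $\xi_{pqr}$ are independent uniformly distributed phases, or independent standard complex Gaussians. They are drawn once and do not depend on time. We write $\mathbb E$ for the average over them.

A cubic Hamiltonian must be completed at very high excitation. We let the evolution be generated by any self-adjoint operator $\tilde H$, measurable in $\xi$, that acts as $H$ on states with at most $\Lambda_N$ photons, where $\Lambda_N/N\to\infty$. Truncating $H$ at $\Lambda_N+1$ photons is one example. The results do not depend on this choice.

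The cavity starts in a Fock state $|\nu\rangle=|\nu_1,\dots,\nu_N\rangle$. We assume that the occupations are bounded uniformly in $N$ and have a limiting profile:

$$
\frac1N\sum_k f(\Omega_k)\,\nu_k\to\int_0^1 f(x)\,n_0(x)\,dx \tag{3}
$$

for all continuous $f$. Here $n_0\ge0$ is piecewise $C^1$, and the energy per mode $U=\int_0^1xn_0\,dx$ is positive. For instance, one may put one photon in each mode of a narrow band and leave all other modes empty. We measure the photon spectrum through the observables

$$
O_f=\frac1N\sum_k f(\Omega_k)\,a_k^\dagger a_k , \tag{4}
$$

with $f$ real and piecewise continuous, $|f|\le1$. We write $\mathrm{Prob}_t$ for quantum probabilities in the state $\psi(t)=e^{-i\tilde Ht}|\nu\rangle$ at fixed couplings.

Put $K(y,z)=W(y,z,y+z)$, $n^<=n$ and $n^>=1+n$. In the slow time $\tau=\lambda^2t$ the kinetic equation reads

$$
\partial_\tau n=\Gamma^<(1+n)-\Gamma^>n,\qquad n(0,x)=n_0(x), \tag{5}
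$$

$$
\Gamma^\gtrless(x)=2\pi\int_0^xK(y,x-y)\,n^\gtrless(y)\,n^\gtrless(x-y)\,dy+4\pi\int_0^{1-x}K(x,y)\,n^\lessgtr(y)\,n^\gtrless(x+y)\,dy. \tag{6}
$$

This is the continuum form of the equation of Ref. [1]. Their squared coupling corresponds to $\lambda^2W/2N^2$, the mean square of $(M_{pqr}+M_{qpr})/2$. Our first result is that the exact dynamics follows this equation.

**Theorem 1.** *Equation (5) has a solution $n(\tau,x)\ge0$ for all $\tau\ge0$, unique among locally bounded solutions. For every $\tau_*>0$ there are $\lambda_*,C>0$ such that, for all $\lambda\le\lambda_*$ and all $f$,*

$$
\lim_{N\to\infty}\mathbb E\sup_{0\le t\le\tau_*/\lambda^2}\mathrm{Prob}_t\Big(\Big|O_f-\int_0^1f(x)\,n(\lambda^2t,x)\,dx\Big|>C\lambda\Big)=0 . \tag{7}
$$

The statement therefore concerns a typical single device and a typical single measurement. It holds over the whole time interval, and $\tau_*$ is arbitrary.

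The second result is thermalization. Let $n_B(x)=1/(e^{\beta x}-1)$, where $\beta$ is the unique positive solution of

$$
\int_0^1\frac{x\,dx}{e^{\beta x}-1}=U . \tag{8}
$$

For small $U$ this gives $\beta\approx\pi/\sqrt{6U}$, in agreement with the temperature found in Ref. [1].

**Theorem 2.** *Suppose that $K(y,z)>0$ for all $y,z\ge0$ with $y+z\le1$. Then $\int_0^1x\,|n(\tau,x)-n_B(x)|\,dx\to0$ as $\tau\to\infty$. Consequently, for every $\varepsilon>0$ there is a $\tau_\varepsilon$ such that, for every $\tau_*>\tau_\varepsilon$, all sufficiently small $\lambda$ and all $f$,*

$$
\lim_{N\to\infty}\mathbb E\sup_{\tau_\varepsilon\le\lambda^2t\le\tau_*}\mathrm{Prob}_t\Big(\Big|\frac1N\sum_kf(\Omega_k)\,\Omega_ka_k^\dagger a_k-\int_0^1\frac{f(x)\,x\,dx}{e^{\beta x}-1}\Big|>\varepsilon\Big)=0 . \tag{9}
$$

The energy in every frequency window thus takes its Planck value and keeps it, with no revival during the observation time. Constant $W$, the random-phase version of one of the two cases simulated in Ref. [1], is included.

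The proofs are given in the Supplemental Material. The main obstacle is that the elementary bound on the melonic series guarantees convergence only for $t\lesssim1/\lambda$, whereas relaxation takes a time $1/\lambda^2$. We overcome it with an estimate that holds for all states. Let $\mathcal L=i[H,\cdot\,]$, and let $P_R$ project on states with at most $RN$ photons. For each fixed $\ell$, with probability tending to one,

$$
\|(\mathcal L^\ell O_f)P_R\|\le C^{\ell+1}\ell!+o(1)\qquad(N\to\infty), \tag{10}
$$

where $C$ does not depend on $\ell$.

The link between factorial growth of nested commutators and analyticity in time is familiar from lattice spin systems [13]. Here the operators are unbounded and every mode couples to every other, so Eq. (10) needs a new argument. We show that all nonplanar contractions of the coupling tensor are negligible, uniformly in the state. Planar contractions are few enough to give the factorial.

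By Eq. (10), every large-$N$ limit of the dynamics is analytic in time as long as the photon number per mode stays bounded. The limit is then determined by its Taylor coefficients at $t=0$, which are those of the Kadanoff–Baym equations [14]. These equations in turn keep the photon number bounded, and they reduce to Eq. (5) with error $O(\lambda)$. Because Eq. (10) is an operator bound, we never have to show that the modes stay uncorrelated.

**Discussion:** The theorems give a sufficient condition for the thermalization proposed in Ref. [1]. With random coupling phases, it occurs when the free spectral range is taken to zero at a fixed small relaxation rate, that is, in the regime $\Delta\Omega\ll\lambda^2\ll1$ with the limits in this order. We know of no earlier published derivation of a nonlinear kinetic equation for bosons from a time-independent Hamiltonian that continues to thermal equilibrium.

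The result has definite limits. The argument gives no explicit value of $N$ for given $\lambda$, and it does not show that a small free spectral range is necessary. It concerns populations summed over frequency windows, at extensive energy, so the single-photon initial state simulated in Ref. [1] is not covered. Neither are phase-coherent couplings, or profiles that vary on the scale of one mode spacing. For smooth profiles that vanish at zero frequency, Theorem 1 applies but Theorem 2 does not.

**References**

[1] J. P. Pekola and B. Karimi, *Thermalization via three-wave mixing*, arXiv:2404.19511.

[2] N. Mehta, R. Kuzmin, C. Ciuti and V. E. Manucharyan, arXiv:2203.17186.

[3] E. Varvelis, M. Resch and J. Ankerhold, arXiv:2607.27028.

[4] G. Craciun and M.-B. Tran, arXiv:1608.05438.

[5] Y. Deng and Z. Hani, arXiv:2104.11204; arXiv:2311.10082.

[6] D. Benedetto, F. Castella, R. Esposito and M. Pulvirenti, arXiv:math-ph/0301025; arXiv:math/0503319.

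[7] L. Erdős, M. Salmhofer and H.-T. Yau, arXiv:math-ph/0302034.

[8] T. Chen and M. Hott, J. Stat. Phys. **190**, 85 (2023).

[9] P. S. Madsen, P. T. Nam, H. Spohn and M.-B. Tran, arXiv:2605.13499.

[10] R. H. Kraichnan, J. Math. Phys. **2**, 124 (1961).

[11] X.-Y. Hu and V. Rosenhaus, arXiv:2303.03421; V. Rosenhaus and D. Schubring, arXiv:2610.19130.

[12] S. Dartois, O. Evnin, L. Lionni, V. Rivasseau and G. Valette, arXiv:1810.01848.

[13] D. E. Parker, X. Cao, A. Avdoshkin, T. Scaffidi and E. Altman, Phys. Rev. X **9**, 041017 (2019).

[14] L. P. Kadanoff and G. Baym, *Quantum Statistical Mechanics* (Benjamin, 1962); L. V. Keldysh, Sov. Phys. JETP **20**, 1018 (1965).

[15] R. Vershynin, *High-Dimensional Probability* (Cambridge University Press, 2018).

[16] A. Lempel, S. Even and I. Cederbaum, in *Theory of Graphs* (Gordon and Breach, 1967), p. 215.

[17] J. A. Mingo and R. Speicher, J. Funct. Anal. **262**, 2272 (2012).

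[18] R. Gurau, Ann. Inst. H. Poincaré Probab. Statist. **50**, 1474 (2014).

[19] W. T. Tutte, Canad. J. Math. **15**, 249 (1963).

[20] A. H. M. Kierkels and J. J. L. Velázquez, J. Stat. Phys. **159**, 668 (2015); A. Soffer and M.-B. Tran, Commun. Math. Phys. **376**, 2229 (2020).

---

# Supplemental Material

Constants $C,c>0$ may change from line to line. They may depend on $W$, the initial data, $\tau_*$ and $R$, but not on $N$, $\lambda$ or the order $\ell$. We extend $W$ to a smooth periodic function, so that its Fourier coefficients decay faster than any power.

## Global solution of the kinetic equation

Split $[0,1]$ into finitely many intervals on which $n_0$ is $C^1$. Let $\mathcal B$ be the space of functions that belong to the Sobolev space $H^1$ on each interval, with norm $\|\cdot\|$. Multiplication is continuous in $\mathcal B$, and the norm controls the supremum and the total variation.

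The convolution of a bounded function with a function of bounded variation is Lipschitz. Hence $\Gamma^\gtrless$ are continuous quadratic maps on $\mathcal B$, and

$$
\|\Gamma^\gtrless\|_\infty+\|\partial_x\Gamma^\gtrless\|_\infty\le C(1+\|n\|_\infty)(1+\|n\|). \tag{S1}
$$

Equation (5) therefore has a local solution in $\mathcal B$, and it is unique even in $L^\infty$. It is nonnegative: replacing $n$ by $|n|$ in Eq. (6) gives an equation that preserves positivity, and uniqueness identifies the two solutions.

For bounded $\varphi$ put $\Delta\varphi(y,z)=\varphi(y)+\varphi(z)-\varphi(y+z)$. Then

$$
\int\varphi\,\partial_\tau n\,dx=2\pi\iint_{y+z\le1}K\,\Delta\varphi\,\big[n(y+z)\big(1+n(y)+n(z)\big)-n(y)n(z)\big]\,dy\,dz . \tag{S2}
$$

Taking $\varphi=x$ shows that $\int xn\,dx=U$ at all times. After a change of variables, the part of Eq. (S2) that is quadratic in $n$ becomes

$$
4\pi\iint_{y<z\le1}b_\varphi(y,z)\,n(y)n(z)\,dy\,dz,\qquad b_\varphi=(K\Delta\varphi)(y,z-y)-(K\Delta\varphi)(y,z)\,\mathbf 1_{y+z\le1}. \tag{S3}
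$$

For $\varphi=1$ we have $b_\varphi\le Cz$, because $K$ is Lipschitz and $y+z>1$ forces $z>1/2$. Thus $I_0=\int n\,dx$ satisfies $\dot I_0\le CU(1+I_0)$.

Next, $|\Gamma^>-\Gamma^<|\le C(1+I_0)$ and $\Gamma^<\le CI_0(1+\|n\|_\infty)$. Gronwall's inequality then bounds $\|n\|_\infty$ on finite time intervals. A second application, using Eq. (S1), bounds $\|n\|$. Hence $n\in C^1([0,\infty);\mathcal B)$.

## Two-time equations and their weak-coupling limit

For a pair $g=(g^>,g^<)\in\mathcal B^2$ and real $v$, define

$$
\Sigma^\gtrless_x[g](v)=\iint_{[0,1]^2}\Big[W(y,z,x)\,e^{-i(y+z)v}g_y^\gtrless g_z^\gtrless+2W(x,y,z)\,e^{i(y-z)v}\,\overline{g_y^\lessgtr}\,g_z^\gtrless\Big]dy\,dz .
$$

For a two-time function $g(t,s)$ write $\Sigma(t,u)=\Sigma[g(t,u)](t-u)$. A superscript $\rho$ denotes the $>$ component minus the $<$ component. The Kadanoff–Baym equations, in the interaction picture, are $\partial_tg=\lambda^2\Phi[g]$ with

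$$
\Phi^\gtrless[g](t,s)=-\int_0^te^{ix(t-u)}\Sigma^\rho(t,u)\,g^\gtrless(u,s)\,du+\int_0^se^{ix(t-u)}\Sigma^\gtrless(t,u)\,g^\rho(u,s)\,du . \tag{S4}
$$

We impose $g(s,t)=\overline{g(t,s)}$ and $g(0,0)=(1+n_0,n_0)$, and use the integral form

$$
g(t,s)=\mathcal T[g](t,s)\equiv g(0,0)+2\lambda^2\,\mathrm{Re}\int_0^s\Phi[g](u,u)\,du+\lambda^2\int_s^t\Phi[g](u,s)\,du,\qquad s\le t. \tag{S5}
$$

Put $t_*=\tau_*/\lambda^2$ and $\mu_f(t)=\int f(x)\,g_x^<(t,t)\,dx$.

**Lemma 1.** *For sufficiently small $\lambda$, Eq. (S5) has a continuous $\mathcal B^2$-valued solution on $[0,t_*]^2$, and $\|g^<(t,t)-n(\lambda^2t)\|\le C\lambda$. The function $\mu_f$ is real analytic on $[0,t_*]$.*

*Proof.* Expand $W$ in its Fourier series and integrate by parts once in $y$ and once in $z$. This gives

$$
\|\Sigma[g](v)\|\le C\|g\|^2(1+|v|)^{-2}, \tag{S6}
$$

together with the corresponding bound for differences. We also need, for $\mathcal B$-valued $F$,

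$$
\Big\|\int e^{ixv}F(v)\,dv\Big\|\le C\Big(\int(1+|v|)^2\|F(v)\|^2\,dv\Big)^{1/2}. \tag{S7}
$$

Terms in which no $x$ derivative falls on the exponential obey this by the Cauchy–Schwarz inequality. The remaining term is $\Psi(x,x)$, where $\Psi(x,y)=\int iv\,e^{ixv}F_y(v)\,dv$. We have $|\Psi(x,x)|\le C\|\Psi(x,\cdot)\|$, and Plancherel's theorem in $x$ proves Eq. (S7).

Let $\|g\|_t$ be the supremum of the norm over $[0,t]^2$. On bounded sets, Eqs. (S6) and (S7) give

$$
\|\mathcal T[g]-\mathcal T[g']\|_t\le C\lambda^2\int_0^t\|g-g'\|_u\,du , \tag{S8}
$$

with $C$ independent of $t$.

We now construct an approximate solution. Set

$$
\kappa^\gtrless(\tau)=\int_0^\infty e^{ixv}\,\Sigma^\gtrless[(1+n(\tau),n(\tau))](v)\,dv,\qquad\kappa=\kappa^>-\kappa^< .
$$

By Eq. (S7), these functions are continuous in $\tau$ with values in $\mathcal B$. The self-energy here is integrable in $v$ and is the Fourier transform of a real continuous function, so Fourier inversion gives $2\,\mathrm{Re}\,\kappa^\gtrless=\Gamma^\gtrless$. For $s\le t$ define

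$$
h^\gtrless(t,s)=n^\gtrless(\lambda^2s)\exp\Big(-\int_{\lambda^2s}^{\lambda^2t}\kappa(\tau)\,d\tau\Big),\qquad h(s,t)=\overline{h(t,s)} .
$$

On $[0,t_*]^2$, $h$ is bounded and has Lipschitz constant $C\lambda^2$.

In $\Phi[h](t,s)$, replace $u$ by $t$ in every factor $h$. By Eqs. (S6) and (S7) the error is at most

$$
C\Big(\int_0^\infty(1+v)^{-2}\min(1,\lambda^4v^2)\,dv\Big)^{1/2}\le C\lambda .
$$

By the same estimates, the part of either integral with $t-u\ge v_0$ has norm at most $C(1+v_0)^{-1/2}$. Using $h^\rho(s,s)=1$, we obtain

$$
\begin{aligned}
\Phi^\gtrless[h](t,s)&=-\kappa(\lambda^2t)\,h^\gtrless(t,s)+O\big(\lambda+(1+t-s)^{-1/2}\big),\\
2\,\mathrm{Re}\,\Phi^\gtrless[h](s,s)&=\big[\Gamma^\gtrless-(\Gamma^>-\Gamma^<)\,n^\gtrless\big](\lambda^2s)+O\big(\lambda+(1+s)^{-1/2}\big).
\end{aligned}
$$

For both components the bracket equals $\partial_\tau n$. Integration therefore gives $\|\mathcal T[h]-h\|_{t_*}\le C\lambda$. By Eq. (S8), the Picard iteration started at $h$ stays within $C\lambda e^{C\tau_*}$ of $h$ and converges, provided $\lambda$ is small. This proves the first claim.

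For analyticity, let $g_\zeta(t,s)=g(\zeta t,\zeta s)$ with $0\le\zeta\le1$. On the fixed square $[0,t_*]^2$ it solves Eq. (S5), with $\lambda$ and the frequencies in all phases multiplied by $\zeta$. That equation is a real polynomial in $g$, with coefficients analytic in $\zeta$. The derivative of its right side obeys a Volterra bound like Eq. (S8), so the identity minus this derivative is invertible. The analytic implicit function theorem shows that $g_\zeta$ is real analytic in $\zeta$. Hence so is $\mu_f(\zeta t_*)$. ∎

## Perturbation series

**Lemma 2.** *For each fixed $\ell$, as $N\to\infty$,*

$$
\mathbb E\langle\nu|\mathcal L^\ell O_f|\nu\rangle\to\mu_f^{(\ell)}(0),\qquad\mathbb E\langle\nu|\mathcal L^\ell(O_f^2)|\nu\rangle\to(\mu_f^2)^{(\ell)}(0).
$$

*Proof.* This is the melonic expansion [10–12], adapted to Fock states. All series in this proof are formal series in $\lambda$.

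Let $G_j^>(t,s)=\mathbb E\langle\nu|a_j(t)a_j^\dagger(s)|\nu\rangle$ and $G_j^<(t,s)=\mathbb E\langle\nu|a_j^\dagger(s)a_j(t)|\nu\rangle$. Let $\mathcal C$ be the contour from $0$ to $t_*$ and back, with ordering $\mathsf T$. Define $G_j(t,s)$ to be $G_j^>$ when $t$ follows $s$ on $\mathcal C$, and $G_j^<$ otherwise.

Write $X_{pqr}=a_p^\dagger a_q^\dagger a_r$ and $W_{pqr}=W(\Omega_p,\Omega_q,\Omega_r)$. In terms of freely evolving operators, the Gaussian average of the Dyson series is

$$
G_j(t,s)=\Big\langle\nu\Big|\,\mathsf T\,a_j(t)a_j^\dagger(s)\exp\Big[-\frac{\lambda^2}{N^2}\sum_{p,q,r}W_{pqr}\iint_{\mathcal C}X_{pqr}(u)X_{pqr}^\dagger(u')\,du\,du'\Big]\Big|\nu\Big\rangle .
$$

For random phases the exponent also contains higher powers of each summand. Each of these involves a single triple and carries a factor $N^{-4}$ or smaller.

A term of order $\lambda^{2m}$ is labelled by a list of $m$ triples. Its expectation value factorizes over modes, and it is bounded because the $\nu_k$ are bounded. If a group of triples shares no mode with $j$ or with the other triples, its factor vanishes. Indeed, moving its latest vertex to the other branch of $\mathcal C$ preserves the operator order and reverses the sign of $du$.

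A list connected to $j$ contains at most $2m$ further modes. Equality holds exactly for trees, which are built from $j$ by repeatedly attaching a triple with one old mode and two distinct new ones. The weight is $N^{-2m}$, so all other lists contribute $O(1/N)$. The same count disposes of the extra terms for random phases.

In the sum over trees we may allow labels to coincide, treating each new mode as an independent copy. This again costs $O(1/N)$. The triples attached to $j$ then exponentiate, and the branch beyond each new mode $p$ sums to $G_p$. Up to $O(1/N)$ at each order,

$$
\begin{aligned}
G_j(t,s)&=\Big\langle\nu_j\Big|\,\mathsf T\,a_j(t)a_j^\dagger(s)\exp\Big[-\lambda^2\iint_{\mathcal C}a_j^\dagger(u)\,\Sigma_j(u,u')\,a_j(u')\,du\,du'\Big]\Big|\nu_j\Big\rangle,\\
\Sigma_j(u,u')&=\frac1{N^2}\sum_{p,q}\big[W_{pqj}\,G_p(u,u')G_q(u,u')+2W_{jpq}\,G_p(u',u)G_q(u,u')\big].
\end{aligned}
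$$

Differentiating the first line, and using only $[a_j,a_j^\dagger]=1$, gives

$$
(\partial_t+i\Omega_j)G_j(t,s)=-\lambda^2\int_{\mathcal C}\Sigma_j(t,u)\,G_j(u,s)\,du\qquad(t\ne s).
$$

Split the contour at $t$ and $s$. The result is Eq. (S4) for $e^{i\Omega_j(t-s)}G_j^\gtrless$, with self-energy $\Sigma_j$ and initial values $(1+\nu_j,\nu_j)$.

For given $\Sigma_j$ this equation is linear. By induction on the order, $G_j^\gtrless$ is therefore, up to $o(1)$ uniformly in $j$, an affine function of $\nu_j$ with coefficients continuous in $\Omega_j$. At each step Eq. (3) turns the sums in $\Sigma_j$ into integrals, with $\nu_j$ replaced by $n_0$. The limit is the unique formal solution of Eq. (S5). Wick's theorem for the initial state has not been used.

For $O_f^2$ there are two starting modes $j,j'$. The terms with $j=j'$ contribute $O(1/N)$. A list of $m$ triples that connects $j$ to $j'\ne j$ has at most $2m-1$ further modes, so these lists also contribute $O(1/N)$. The remaining terms factorize as $N\to\infty$.

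Finally, each Dyson coefficient is an entire function of $t$. The counting above bounds it uniformly in $N$ on complex discs, so its Taylor coefficients converge too. The coefficient of $\lambda^{2m}$ is $O(t^{2m})$, both here and in the iteration of Eq. (S5). Only finitely many orders therefore enter the $\ell$th derivative at $t=0$, and the lemma follows. ∎

## Bounds on tensor networks

Let $T=M/\lambda$. Let $\mathcal A_N$ be the event that

* each of the three maps $\mathbb C^N\to\mathbb C^N\otimes\mathbb C^N$ defined by $T$ has norm at most $C_0$, and
* $|\sum T_{pqr}u_pu'_qu''_r|\le C_0N^{-1/2}$ for all unit vectors $u,u',u''$.

For fixed unit test vectors, each of these forms exceeds $\eta$ in modulus with probability at most $4e^{-c\eta^2N^2}$. The required nets have $e^{CN^2}$ and $e^{CN}$ points, respectively. For a large constant $C_0\ge1$, the standard net argument [15] shows that $\mathcal A_N$ has probability at least $1-e^{-N}$.

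A *network* is a connected multigraph $Y$ with $m$ trivalent vertices and any number of univalent ends. Loops are allowed. Each vertex carries $T$ or $\overline T$, each edge a matrix of norm at most $1$, and each end a vector of norm at most $\sqrt N$. Its value is obtained by contracting all indices. Let $Z_Y$ be the supremum of the modulus of the value over all these choices.

**Lemma 3.** *On $\mathcal A_N$ we have $Z_Y\le C_0^mN$. If $Y$ is not planar, then $Z_Y/N\to0$ in probability.*

*Proof.* For $m=0$ the network is a segment or a circle, and the bound is immediate. Suppose next that $m>0$ and that $Y$ has no ends and no bridges. Since $Y$ is cubic, it then has no loops and no cut vertices.

*Deterministic bound.* Given any edge of such a graph, the vertices can be ordered so that its endpoints come first and last, and every other vertex has both an earlier and a later neighbour [16]. Cut the chosen edge. In this order each vertex acts as a map from one index to two, or from two to one, with norm at most $C_0$. The value is thus $\mathrm{tr}(Q'Q)$, where $Q:\mathbb C^N\to\mathbb C^{N^2}$ is the first vertex and $\|Q'\|\le C_0^{m-1}$. With $\|\cdot\|_F$ the Frobenius norm,

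$$
|\text{value}|\le C_0^{m-1}\sqrt N\,\|Q\|_F\le C_0^mN . \tag{S9}
$$

*Mean value.* Fix the edge matrices and expand the mean in cumulants of $\xi$. A term is a partition of the vertices into $b$ blocks. Each block contains equally many $T$ and $\overline T$, all with the same index triple, so $b\le m/2$. The term carries a factor $N^{-m}$. Each block also carries an integer power of $W$, whose Fourier expansion only inserts diagonal unitary matrices.

What remains is a sum over the indices of a graph with $3b$ nodes, one for each block and tensor slot. All its degrees are even, so its components have no bridges. For a connected bridgeless graph with matrices on its edges, the sum over all node indices is at most $N$ times the product of the operator norms [17]. If there are $F$ components, the term is therefore $O(N^{F-m})$.

The bipartite graph that joins each block to the components of its three nodes is connected and has $3b$ edges. Hence $F\le2b+1\le m+1$. If $F=m+1$, all blocks are pairs and this bipartite graph is a tree. Some pair is then adjacent to two leaves, which means that its two vertices are joined by a double edge. Removing this pair and joining the two loose edges leaves a smaller graph with the same property. Thus $Y$ arises from a circle by repeated insertion of double edges, and it is planar. This is the usual melonic counting [18]. For nonplanar $Y$ we conclude that the mean is $O(1)$, uniformly in the edge matrices.

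*Uniformity.* Any vertex can be placed first in Eq. (S9). Changing one vertex at a time shows that the value is Lipschitz in $\xi$, with constant $C_mN^{-1/2}$, on the set where the first condition of $\mathcal A_N$ holds.

Extend its real and imaginary parts to Lipschitz functions of all $\xi$. This changes the mean by $o(1)$, since the functions agree on $\mathcal A_N$ and have polynomially bounded second moments. A uniform phase is a Lipschitz function of a Gaussian variable. For both laws of $\xi$, Gaussian concentration [15] therefore bounds the probability of a deviation $\varepsilon N$ from the mean by $4\exp(-c_m\varepsilon^2N^3)$.

The edge matrices have an $\varepsilon$-net in operator norm with $\exp(C_{m,\varepsilon}N^2)$ points. By Eq. (S9), passing to the net changes the value by at most $C_m\varepsilon N$ on $\mathcal A_N$. Since $N^3\gg N^2$, a union bound gives $Z_Y/N\to0$ in probability.

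*General networks.* We use induction on $m$. A vertex attached to an end is a matrix of norm at most $C_0$, by the second condition of $\mathcal A_N$. It can be absorbed into an edge, which lowers $m$ and does not affect planarity.

If there are no ends but there is a bridge, cut it into two ends. This gives networks $Y_1,Y_2$ with fewer vertices. Each defines a vector of norm at most $Z_{Y_i}/\sqrt N$, so $Z_Y\le Z_{Y_1}Z_{Y_2}/N$. If $Y$ is not planar, one of $Y_1,Y_2$ is not planar. Both claims follow. ∎

## Nested commutators

**Lemma 4.** *Let $R\ge1$, and let $A=O_f$ or $O_f^2$. On $\mathcal A_N$, for $N\ge\ell+2$,*

$$
\|(\mathcal L^\ell A)P_R\|\le C^{\ell+1}\ell!+\epsilon_{N,\ell}.
$$

*For fixed $\ell$, the error $\epsilon_{N,\ell}$ is bounded on $\mathcal A_N$ uniformly in $N$ and tends to zero in probability. Moreover, the parts $V_\pm$ of $V$ that raise and lower the photon number satisfy $\|V_\pm P_R\|\le CN$ on $\mathcal A_N$.*

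*Proof.* The antinormal symbol $B(\alpha)$ of a polynomial operator $B$ is obtained by moving all annihilation operators to the left and replacing $a,a^\dagger$ by $\alpha,\bar\alpha$. With coherent states $|\alpha\rangle$, we have $B=\pi^{-N}\int B(\alpha)|\alpha\rangle\langle\alpha|\,d^{2N}\alpha$. Thus $B$ is the compression of a multiplication operator, and

$$
\|B\psi\|^2\le\pi^{-N}\int|B(\alpha)|^2\,|\langle\alpha|\psi\rangle|^2\,d^{2N}\alpha .
$$

Let $\mathcal N=\sum_ka_k^\dagger a_k$. In the measure on the right, the $d$th moment of $|\alpha|^2$ is $\langle\prod_{i=0}^{d-1}(\mathcal N+N+i)\rangle$. For $d\le N$ it follows that

$$
|B(\alpha)|\le\gamma\,(1+|\alpha|^2/N)^{d/2}\ \text{ for all }\alpha\quad\Longrightarrow\quad\|BP_R\|\le\gamma\,(R+3)^{d/2}. \tag{S10}
$$

The symbols of $V_\pm$ are sums of three one-vertex networks, two of which have a loop. Lemma 3 and Eq. (S10) give the bound on $V_\pm$.

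Up to a constant, the symbol of $O_f$ is $1/N$ times a segment that carries the diagonal matrix $f$ and has ends $\bar\alpha,\alpha$. The symbol of a product $BB'$ is the sum over all ways of contracting factors $\bar\alpha$ of $B$ with factors $\alpha$ of $B'$, with a sign $-1$ per contraction. In a commutator the uncontracted terms cancel. Each application of $\mathcal L$ therefore does one of two things:

* $H_0$ inserts the diagonal matrix $\pm i\Omega$ at one end;
* $V$ adds a vertex, possibly with a loop, and joins at least one of its legs to existing ends.

For $\ell\ge1$, the symbol of $\mathcal L^\ell O_f$ is thus a sum of connected networks with at most $\ell+2$ ends. Each has a coefficient of modulus at most $1/N$. A term with $m$ vertices is bounded by $(Z_Y/N)(1+|\alpha|^2/N)^{(\ell+2)/2}$. The nonplanar terms are finite in number, and by Lemma 3 they make up $\epsilon_{N,\ell}$.

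It remains to count the planar terms. A term is determined by the $m$ steps at which vertices are added, the end chosen at each other step, and the final labelled graph. The labels record the initial segment and the order, type and tensor slots of the vertices. Regarding the initial segment as a bivalent root, the graph has at most $3m+2$ edges. There are at most $12^e$ rooted planar maps with $e$ edges [19], so there are at most $C^{m+1}m!$ such labelled planar graphs. The number of planar terms is at most

$$
\sum_{m=0}^\ell\binom\ell m(\ell+2)^{\ell-m}\,C^{m+1}m!\le(C')^{\ell+1}\,\ell! .
$$

Lemma 3 and Eq. (S10) now prove the claim for $O_f$. The case $\ell=0$ is trivial.

For $O_f^2$ use Leibniz's rule. For $k\le\ell\le N$, the operator $\mathcal L^kO_f$ maps the range of $P_R$ into that of $P_{R+1}$. Also $\sum_k\binom\ell k\,k!\,(\ell-k)!=(\ell+1)\,\ell!$. The claim follows with a larger $C$. ∎

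## Exact evolution: proof of Theorem 1

Fix $\lambda$ as in Lemma 1. Choose $R\ge1$ larger than all $\nu_k$ and larger than $\max_{t\le t_*}\mu_1(t)$, where $\mu_1$ corresponds to $f=1$. Let $H'=P_{3R}HP_{3R}$.

*Short times.* Work on $\mathcal A_N$. Let $\phi(t)$ evolve under $H'$ from a vector $\phi(t_0)$ of norm at most $1$ in the range of $P_R$. By Lemma 4, the anti-Hermitian part of $e^{\mathcal N}H'e^{-\mathcal N}$ has norm at most $CN$. Hence $\|e^{\mathcal N}\phi(t)\|\le e^{RN+CN|t-t_0|}$. There is therefore a $\delta>0$, independent of $N$ and $t_0$, such that

$$
\|(1-P_{2R})\phi(t)\|\le e^{-N/2}\qquad(|t-t_0|\le\delta). \tag{S11}
$$

For large $N$ we have $(\tilde H-H')\phi=(1-P_{3R})V_+(1-P_{2R})\phi$. Duhamel's formula gives

$$
\|e^{-i\tilde H(t-t_0)}\phi(t_0)-\phi(t)\|\le CNe^{-N/2}\qquad(|t-t_0|\le\delta). \tag{S12}
$$

Let $A=O_f$ or $O_f^2$. For fixed $\ell$ and large $N$, the $\ell$-fold commutator of $A$ with $iH'$ agrees with $\mathcal L^\ell A$ on the range of $P_{2R}$. On the range of $P_{3R}$ it is polynomially bounded in $N$. Lemma 4, applied with $2R$, and Eq. (S11) give

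$$
\Big|\frac{d^\ell}{dt^\ell}\langle\phi(t)|A|\phi(t)\rangle\Big|\le C^{\ell+1}\ell!+\epsilon_{N,\ell}+o(1)\qquad(|t-t_0|\le\delta). \tag{S13}
$$

This holds however $\phi(t_0)$ depends on the couplings.

*Continuation.* Call $t_0\in[0,t_*]$ *good* if, for all $f$ and all $\varepsilon>0$,

$$
\mathbb E\sup_{t\le t_0}\mathrm{Prob}_t\big(|O_f-\mu_f(t)|>\varepsilon\big)\to0\qquad(N\to\infty).
$$

By Eq. (3), $t_0=0$ is good. We show that if $t_0$ is good, so is $\min(t_0+\delta,t_*)$.

Take $\phi(t_0)=P_R\psi(t_0)$ and $J=[t_0-\delta,t_0+\delta]\cap[0,t_*]$. Goodness for $f=1$ gives $\mathbb E\|(1-P_R)\psi(t_0)\|^2\to0$. Together with Eq. (S12), this yields

$$
\mathbb E\Big[\mathbf 1_{\mathcal A_N}\sup_{t\in J}\|\psi(t)-\phi(t)\|^2\Big]\to0 . \tag{S14}
$$

Define

$$
F_N(t)=\mathbb E\big[\mathbf 1_{\mathcal A_N}\|(O_f-\mu_f(t))\phi(t)\|^2\big].
$$

By Eq. (S13) and the Arzelà–Ascoli theorem, every subsequence has a further subsequence along which the averaged first and second moments of $O_f$ converge on $J$, with all derivatives. The $\ell$th derivatives of their limits are bounded by $C^{\ell+1}\ell!$, so the limits are real analytic. Since $\mu_f$ is analytic, the corresponding limit $F$ of $F_N$ is real analytic on $J$. There are two cases.

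* If $t_0=0$, then $\phi(0)=|\nu\rangle$, and Lemma 2 shows that every derivative of $F$ vanishes at $0$. The indicator may be dropped in applying that lemma, because the matrix elements have polynomially bounded second moments and $\mathcal A_N$ fails with probability at most $e^{-N}$.
* If $t_0>0$, then $F=0$ on the part of $J$ before $t_0$. This follows from goodness, Eq. (S14) and the bound $\|O_fP_{3R}\|\le3R$.

In either case $F$ vanishes identically. Hence $F_N\to0$ on $J$ along the full sequence.

On $\mathcal A_N$, the function $\|(O_f-\mu_f(t))\phi(t)\|^2$ is Lipschitz in $t$ uniformly in $N$, by Eq. (S13) with $\ell=1$. Its supremum over $J$ therefore also tends to zero in mean. Chebyshev's inequality and Eq. (S14) show that $\min(t_0+\delta,t_*)$ is good.

After finitely many steps, $t_*$ is good. Lemma 1 gives $|\mu_f(t)-\int f\,n(\lambda^2t)\,dx|\le C\lambda$, and Eq. (7) follows. ∎

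## Relaxation to the Bose–Einstein distribution: proof of Theorem 2

Now $K\ge c>0$. The entropy argument below is standard in outline. The work lies in excluding concentration of energy, which the entropy does not detect.

*No energy accumulates at zero frequency.* We use a concave test function, as is done for classical wave kinetic equations [20]. Take $\varphi=\sqrt x$ and $I=\int\sqrt x\,n\,dx$. Then $0\le\Delta\varphi(y,z)\le\sqrt y$. For $y<z$,

$$
\Delta\varphi(y,z-y)-\Delta\varphi(y,z)=\sqrt{z-y}-2\sqrt z+\sqrt{z+y}\le-\tfrac14y^2z^{-3/2}.
$$

Since $K$ is Lipschitz, this gives

$$
b_\varphi\le-c\,y^2z^{-3/2}+Cz\sqrt y
$$

when $y+z\le1$. The same bound holds when $y+z>1$, because then $z>1/2$, $b_\varphi\le C\sqrt y$ and $y^2z^{-3/2}\le\sqrt y$.

Let $w_k$ be the integral of $n$ over $(2^{-k-1},2^{-k}]$. Keep only pairs $y,z$ in the same dyadic interval, and apply the Cauchy–Schwarz inequality:

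$$
\iint_{y<z}y^2z^{-3/2}n(y)n(z)\,dy\,dz\ge c\sum_{k\ge0}2^{-k/2}w_k^2\ge c'\Big(\sum_{k\ge0}2^{-k/2}w_k\Big)^2\ge c'I^2 .
$$

Equations (S2) and (S3) now give $\dot I\le CU(1+I)-cI^2$. Hence $I$ is bounded for all time, and

$$
\int_0^\delta x\,n(\tau,x)\,dx\le C\sqrt\delta\qquad\text{for all }\tau\ge0,\ \delta\in(0,1). \tag{S15}
$$

*Entropy production.* On bounded time intervals, $\partial_\tau n\ge\Gamma^<-Cn$. Thus $n$ stays bounded below on some interval of frequencies. Since $\Gamma^<(x)\ge c\int_x^1n\,dy$, it is bounded below on some $[0,x_0]$ for $\tau>0$. The first term of Eq. (6) extends such a bound from $[0,x_0]$ to $[0,\min(3x_0/2,1)]$. After finitely many steps, $\inf_xn(\tau,x)>0$, locally uniformly in $\tau>0$.

Let $\sigma(n)=(1+n)\ln(1+n)-n\ln n$ and $\theta=n/(1+n)$. Since $\sigma'(n_B)=\beta x$ and the energies agree,

$$
S(\tau)\equiv\int[\sigma(n_B)-\sigma(n)]\,dx=\int[\sigma(n_B)-\sigma(n)+\beta x(n-n_B)]\,dx .
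$$

The last integrand is convex in $n$, nonnegative, and zero only at $n=n_B$. Apply Eq. (S2) with $\varphi=\sigma'(n)=-\ln\theta$. The bracket there equals

$$
(1+n(y))(1+n(z))(1+n(y+z))\,[\theta(y+z)-\theta(y)\theta(z)] .
$$

Using $(a-b)\ln(a/b)\ge(a-b)^2$ for $a,b\in(0,1]$, we find

$$
-\dot S\ge cD,\qquad D=\iint_{y+z\le1}\big(1+n(y+z)\big)\big[\theta(y+z)-\theta(y)\theta(z)\big]^2\,dy\,dz . \tag{S16}
$$

Since $S\ge0$, there are times $\tau_j\to\infty$ with $D(\tau_j)\to0$. Write $n_j,\theta_j$ for the functions at these times.

*Identification of the limit.* Along a subsequence, $\theta_j$ converges weak-$*$ in $L^\infty$ to some $\theta_\infty$ with values in $[0,1]$. By Eq. (S16), $\theta_\infty(y+z)=\theta_\infty(y)\theta_\infty(z)$ almost everywhere.

Let $\Theta$ be the primitive of $\theta_\infty$ with $\Theta(0)=0$. Integrating in $z$ gives $\theta_\infty(y)\Theta(z)=\Theta(y+z)-\Theta(y)$. If $\Theta$ vanishes at a positive point, this identity forces $\Theta\equiv0$. Otherwise it shows that $\theta_\infty$ is continuous on $[0,1)$, and hence exponential. So $\theta_\infty=e^{-\beta'x}$ with $\beta'\in[0,\infty]$, where $\beta'=\infty$ stands for $\theta_\infty=0$.

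The convergence is strong in $L^1$. If $\theta_\infty=0$, this follows from positivity. Otherwise, the primitives $\Theta_j$ converge uniformly, and Eq. (S16) gives

$$
\theta_j(y)\,\Theta_j(1-y)-\Theta_j(1)+\Theta_j(y)\to0\quad\text{in }L^2 .
$$

Thus $\theta_j$ converges in measure. Along a further subsequence, $n_j\to1/(e^{\beta'x}-1)$ almost everywhere. Fatou's lemma and the finite energy exclude $\beta'=0$.

*No energy is lost in the limit.* Fix $\delta>0$. There is an $\eta>0$ such that $x^{-1}\int_0^x\theta_j\,dy\le1-2\eta$ for all $x\ge\delta$ and all large $j$. If $x\ge\delta$ and $\theta_j(x)\ge1-\eta$, the Cauchy–Schwarz inequality gives

$$
\int_0^x[\theta_j(x)-\theta_j(y)\theta_j(x-y)]^2\,dy\ge\delta\eta^2 .
$$

The integral of $n_j$ over these $x$ is therefore at most $D(\tau_j)/(\delta\eta^2)$, which tends to zero. At all other $x\ge\delta$ we have $n_j\le1/\eta$, and dominated convergence applies. Together with Eq. (S15), this shows that the limit has energy $U$. Hence $\beta'=\beta$.

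*Conclusion.* Since $\sigma\ge0$, Fatou's lemma gives $\limsup_jS(\tau_j)\le0$. As $S$ is nonnegative and nonincreasing, $S(\tau)\to0$ as $\tau\to\infty$. Hence $n(\tau)\to n_B$ in measure. The functions $xn(\tau,x)$ and $xn_B(x)$ have equal integrals, so Scheffé's lemma gives $\int x|n-n_B|\,dx\to0$.

Choose $\tau_\varepsilon$ so that this integral is below $\varepsilon/2$ for all $\tau\ge\tau_\varepsilon$. Theorem 1, applied to the function $xf(x)$ with $C\lambda<\varepsilon/2$, gives Eq. (9). ∎
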